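\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{The Erd\H{o}s distinct distances problem in polynomially large grids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that any $n$ points of $\Z^2$ with diameter at most $n^C$ determine $\gg_C n(\log n)^{-1/2}(\log\log n)^{-4}$ distinct distances. For such sets this improves the bound $n/\log n$ of Guth and Katz and establishes Erd\H{o}s's conjecture up to the factor $(\log\log n)^4$. The exponent $1/2$ is optimal. We show that a counterexample must closely resemble a dense subset of a square grid, and we rule out a minimal one by passing to residue classes modulo Gaussian primes.
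\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $D(P)$ denote the number of distinct non-zero distances between the points of a finite set $P\subset\mathbb{R}^2$. How small can $D(P)$ be when $|P|=n$? In 1946, Erd\H{o}s \cite{E46} observed that the $\sqrt n\times\sqrt n$ grid has $D(P)\ll n/\sqrt{\log n}$, since few integers are sums of two squares. He conjectured that no set does better. A long sequence of lower bounds, surveyed in \cite{Sh14}, culminated in the following theorem.

\begin{Theorem}[Guth--Katz \cite{GK15}]\label{thm:GK}
Every set $P$ of $n\ge2$ points in the plane satisfies $D(P)\gg n/\log n$.
\end{Theorem}

The analogous problem in dimensions $d\ge 3$ has recently been resolved \cite{OAI,TYZ}. In the plane a gap of $\sqrt{\log n}$ remains, and we know of no published improvement on Theorem \ref{thm:GK} even for general subsets of $\{1,\dots,n\}^2$. There is a concrete obstacle. Following Elekes and Sharir \cite{ES11}, Guth and Katz bound the number of pairs of segments of equal length by $O(n^3\log n)$ and then apply Cauchy--Schwarz. The square grid attains this bound (see \cite{CSS13}), so the missing factor cannot be recovered from a better count of such pairs.

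In this paper we determine the correct power of the logarithm for lattice points of polynomial size.

\begin{Theorem}[Distinct distances in polynomially large grids]\label{thm:main}
Let $C\ge1$, and let $P\subset\Z^2$ be a set of $n\ge 16$ points with diameter at most $n^C$. Then
\[ D(P)\gg_C\frac{n}{\sqrt{\log n}\,(\log\log n)^4}. \]
\end{Theorem}

\noindent Together with Erd\H{o}s's example, this shows that the minimum of $D(P)$ over such sets is $n/(\log n)^{1/2+o(1)}$.

The proof is inductive, and the diameter hypothesis is not inherited by small subsets. We therefore use a more flexible one. Identify $\Z^2$ with $\Z[i]$ and put $N(z)=|z|^2$. If $\xi=a/b$ with $a,b\in\Z[i]$ coprime and non-zero, the \emph{height} of $\xi$ is $h(\xi)=\log\max(N(a),N(b))$.

\begin{Definition}[Admissible sets]
A finite set $P\subset\Z[i]$ with $|P|\ge2$ is \emph{$(C,L)$-admissible} if
\[ h(z/z')\le C\log|P|\qquad\text{and}\qquad\log N(z)\le e^L \]
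for all non-zero $z,z'\in P-P$.
\end{Definition}

\begin{Theorem}[Main technical result]\label{thm:tech}
For each $C\ge4$ there is a constant $C_0$ such that, for all $L\ge20$, every $(C,L)$-admissible set $P$ of size $n$ satisfies
\[ D(P)\ge\frac n{\mu(n)},\qquad\text{where}\quad\mu(n):=C_0L^4(\log n)^{1/2+1/L}. \]
\end{Theorem}

\subsection*{Remarks}
\begin{enumerate}
\item We do not prove Erd\H{o}s's conjecture in full. We cannot remove the factor $(\log\log n)^4$, and the argument uses both the integrality of the points and the bound on their size.
\item The constant $C$ is arbitrary, so $P$ may be a very sparse subset of its grid. No additive structure and no equidistribution in residue classes is assumed.
\item The exponent $1/2$ emerges in Section \ref{sec:resolve} as the solution $\theta$ of $\frac12\int_0^1\sigma^{-\theta}\,d\sigma=1$. The factor $\frac12$ here is the density of the primes that split in $\Z[i]$.
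\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:tech}]
Put $L=\max(20,\log(2C\log n))$. Then $P$ is $(4C,L)$-admissible, $L\ll_C\log\log n$, and $(\log n)^{1/L}\le e$.
\end{proof}

Section \ref{sec:strategy} reduces Theorem \ref{thm:tech} to three propositions and relates them to earlier work. Section \ref{sec:lemmas} records the results that we quote and proves two lemmas about heights. The propositions are proved in Sections \ref{sec:additive}, \ref{sec:structure} and \ref{sec:resolve}.

\subsection*{Notation}
The letters $p,q$ denote points, $\ell$ a rational prime, and $\pi$ a Gaussian prime up to units, with valuation $v_\pi$. We call $\ell$ \emph{split} if $\ell\equiv1\pmod 4$, and we then fix a factorisation $\ell=\pi\bar\pi$. For $\xi,\xi'\in\Q(i)^\times$ we write $\xi\sim_\ell\xi'$ if $v_\pi(\xi/\xi'-1)>0$. This is an equivalence relation that respects multiplication.

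A \emph{motion} is a map $g(z)=uz+w$ with $|u|=1$, and $u$ is its \emph{rotation}. A \emph{quadruple} is a tuple of points $(p_1,q_1,p_2,q_2)$ with $|q_1-p_1|=|q_2-p_2|\ne0$. It determines a unique motion with $p_1\mapsto p_2$ and $q_1\mapsto q_2$, and hence a rotation. We let $Q(X,Y)$ be the number of quadruples in $X^2\times Y^2$. Finally, $E(X)$ is the additive energy of $X$, the number of solutions to $x_1-x_2=x_3-x_4$ in $X$.

\section{Proof strategy}\label{sec:strategy}

The first step is to find additive structure in a set with few distances.

\begin{Proposition}[Few distances force large additive energy]\label{prop:additive}
For each $C\ge4$ there is a constant $C_1$ such that the following holds. Let $L\ge20$, let $P$ be $(C,L)$-admissible of size $n$, and put $\Lambda=L\sqrt{\log n}$. If $D(P)\le n/(C_1\Lambda)$, then $E(P)\ge n^3e^{-O_C(\Lambda)}$.
\end{Proposition}

Now fix $C\ge4$ and $L\ge20$, take $C_0$ large in terms of $C$, and put
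\[ \gamma:=\frac1{10L},\qquad\delta:=\gamma^2. \]
By a \emph{counterexample} we mean a $(C,L)$-admissible set $P$, of size $n$ say, with $D(P)<n/\mu(n)$. Theorem \ref{thm:GK} shows that any counterexample has
\begin{equation}\label{eq:nlarge}
\log n\ge C_0L^8.
\end{equation}

\begin{Proposition}[Structure of a counterexample]\label{prop:structure}
Let $P$ be a counterexample of size $n$. Then there are a set $P'\subset P$ with $|P'|\ge(1-2\gamma)n$ and a non-zero $d\in\Z[i]$ such that every non-zero $z\in P'-P'$ can be written as
\[ z=d\,\frac ab,\qquad a,b\in\Z[i],\qquad N(a)\le n^{1+\delta},\qquad N(b)\le n^\delta. \]
\end{Proposition}

\begin{Proposition}[Excluding a minimal counterexample]\label{prop:resolve}
A counterexample of least size cannot satisfy the conclusion of Proposition \ref{prop:structure}.
\end{Proposition}

\noindent The last two propositions together prove Theorem \ref{thm:tech}.

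Analysing a minimal counterexample one prime at a time is the method of Green and Walker \cite{GW21} and of Hauke-Treuer, Vazquez and Walker \cite{HVW}, which builds on the work of Koukoulopoulos and Maynard \cite{KM20}. In Section \ref{sec:additive} we use two devices from these papers. Extremality gives a bilinear upper bound for the pieces cut out by a prime, and it also gives a lower bound for the weight of each point. In \cite{GW21,HVW} the bilinear bound forces valuations to concentrate. Here it leads to a dichotomy (Lemma \ref{lem:local}), and the additional alternative is dealt with by means of heights.

In Section \ref{sec:structure} we apply Gallagher's larger sieve argument to intersections of a set with its reflections. This is close to the differenced larger sieve of Green and Harper \cite{GH14}; see also Shao \cite{Shao}. Section \ref{sec:resolve} adapts the logarithmic weighting that Wirsing \cite{W61} used for sums of multiplicative functions, with minimality in place of multiplicativity.

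\section{Incidence and height lemmas}\label{sec:lemmas}

The main estimate of \cite{GK15} states that, for $|P|=n$ and $k\ge2$,
\begin{equation}\label{eq:GK}
\#\{\text{motions }g:\ |P\cap g^{-1}P|\ge k\}\ll n^3/k^2.
\end{equation}
Dyadic summation gives $Q(P,P)\ll n^3\log n$. Since $Q(X,Y)^2\le Q(X,X)Q(Y,Y)$ by Cauchy--Schwarz, it follows that
\begin{equation}\label{eq:GKbip}
Q(X,Y)\ll(|X||Y|)^{3/2}\log n\qquad(X,Y\subset P).
\end{equation}

We also need Elekes's theorem on rich lines in grids, in the form given by Petridis, Roche-Newton, Rudnev and Warren. A \emph{pencil} is a family of lines that are all parallel or all concurrent.

\begin{Lemma}[Rich lines]\label{lem:pencil}
There is an absolute constant $C_2$ with the following property. Let $0<\alpha\le1$ and $M\ge C_2\alpha^{-2}$. Let $X$ be a set of $M$ elements of $\Q(i)$, or of $\F_\ell$ with $\ell\ge C_2\alpha^{-8}M$. Call a line with non-zero finite slope \emph{rich} if it contains at least $\alpha M$ points of $X\times X$. Then there are $O(\alpha^{-8}M)$ rich lines, and any family of at least $\alpha M$ of them contains a pencil of size $\gg\alpha^{19}M$.
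\end{Lemma}

\begin{proof}
Over $\F_\ell$, \cite[Theorem 2.3]{PRRW} states that among any $k$ rich lines either $\gg\alpha^{16}k^3/M^2$ are parallel or $\gg\alpha^8k^2/M$ are concurrent, provided $\alpha\gg M^{-1/2}$ and $\ell\gg\max(k,\alpha^{-2}M)$. If $k$ is a large multiple of $\alpha^{-8}M$ then both counts exceed $k$, which proves the first claim. The choice $k=\lceil\alpha M\rceil$ proves the second. The case of $\Q(i)$ follows on reducing modulo a sufficiently large split prime $\pi$.
\end{proof}

We use three standard facts about finite sets of complex numbers \cite[Chapter 2]{TV}.
\begin{itemize}
\item The equation $x_1-x_2=x_3-x_4$ has at most $\prod_jE(X_j)^{1/4}$ solutions with $x_j\in X_j$.
\item The Ruzsa distance $\mathrm d(X,Y)=\log\big(|X-Y|/\sqrt{|X||Y|}\big)$ satisfies the triangle inequality.
\item (Balog--Szemer\'edi--Gowers.) If $E(X)\ge|X|^3/K$ with $K\ge2$, then some $X'\subset X$ has $|X'|\ge K^{-O(1)}|X|$ and $|X'\pm X'|\le K^{O(1)}|X'|$.
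\end{itemize}

Heights satisfy $h(\xi^j)=|j|h(\xi)$ and $h(\xi\xi')\le h(\xi)+h(\xi')$. A rotation $u\in\Q(i)$ is a unit multiple of $\prod(\pi/\bar\pi)^{v_\pi(u)}$, the product being over split $\ell$, and $h(u)=\sum|v_\pi(u)|\log\ell$. The \emph{weight} of a set of primes is the sum of their logarithms.

\begin{Lemma}[Counting rotations]\label{lem:count}
Let $\cS$ be a finite set of split primes with weight $\Sigma$, and let $H\ge1$.
\begin{enumerate}
\item For any $\eta>0$, there are $O_\eta(e^{\eta(H+\Sigma)})$ rotations $u\in\Q(i)$ with $h(u)\le H$ and with $v_\pi(u)=0$ for all split $\ell\notin\cS$.
\item Let $0<c<1$, and let $\xi_\ell\in\Q(i)^\times$ for $\ell\in\cS$. Let $\mathcal V\subset\Q(i)^\times$ satisfy $h(u/u')\le H$ for all $u,u'\in\mathcal V$. Suppose that for each $u\in\mathcal V$ the set $\{\ell\in\cS:u\sim_\ell\xi_\ell\}$ has weight at least $c\Sigma$. If $\Sigma\ge6H/c^2$, then $|\mathcal V|<2/c$.
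\end{enumerate}
\end{Lemma}

\begin{proof}
By Rankin's trick, the count in (1) is at most $4e^{\eta H}\prod_{\ell\in\cS}(1+2/(\ell^\eta-1))$. Each factor is at most $\ell^\eta$ once $\ell$ is large in terms of $\eta$.

Part (2) is the argument behind the Johnson bound. If $|\mathcal V|\ge2/c$, then by Cauchy--Schwarz there are distinct $u,u'\in\mathcal V$ with $u\sim_\ell u'$ for a set of $\ell$ of weight at least $c^2\Sigma/2$. Write $u/u'=a/b$ in lowest terms. Each such $\ell$ divides $N(a-b)\ne0$, so $c^2\Sigma/2\le H+\log4<3H$, a contradiction.
\end{proof}

The next lemma says that if few rotations account for many quadruples, then these rotations are close together in height. Its last step iterates the Ruzsa triangle inequality along powers of a multiplier, as is usual in work on sums of dilates \cite{B08,KL06}.

\begin{Lemma}[Popular rotations have small height]\label{lem:cluster}
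Let $P$ be $(C,L)$-admissible of size $n$, and let $K_0\ge\max(100,\log n)$. Let $\cQ\subset P^4$ be a set of at least $n^3/K_0$ quadruples, all with rotation in a set $\cU$, and put $K=K_0|\cU|$. Then for every integer $s\ge1$ there is a set $\cQ'\subset\cQ$ with
\[ |\cQ'|\ge n^3(K_0K^{1/s})^{-O(1)} \]
such that $h(u/u')\ll_Cs\log K$ for any two rotations $u,u'$ of quadruples in $\cQ'$.
\end{Lemma}

\begin{proof}
We always have $h(u/u')\le2C\log n$. So we may assume that $s\log K$ is at most a small constant times $\log n$.

Apply the Balog--Szemer\'edi--Gowers theorem repeatedly. This splits $P$ into \emph{pieces} $X$, with $|X|\ge nK^{-O(1)}$ and $|X-X|\le K^{O(1)}|X|$, and a remainder of additive energy at most $n^3/K^8$. For each $u$, at most $4n^3/K^2$ solutions of
\begin{equation}\label{eq:rot}
u(q_1-p_1)=q_2-p_2
\end{equation}
have a variable in the remainder, and we discard these. Classify the other members of $\cQ$ by their rotation and by the pieces $X_1,Y_1,X_2,Y_2$ containing $p_1,q_1,p_2,q_2$. There are $K^{O(1)}$ classes. Discarding the small ones, we retain half of $\cQ$, in classes of size at least $n^3K^{-O(1)}$.

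Consider a retained class. By fixing two of the variables in \eqref{eq:rot}, we see that in each of the pairs $(X_1,Y_1)$, $(X_2,Y_2)$ and $(uX_1,X_2)$, the first set meets a translate of the second in at least $nK^{-O(1)}$ points. The triangle inequality through this intersection gives
\begin{equation}\label{eq:dist}
\mathrm d(X_1,Y_1),\ \mathrm d(X_2,Y_2),\ \mathrm d(uX_1,X_2)\ll\log K.
\end{equation}

Form a graph on the pieces by joining $X_1$ to $Y_1$, and $X_2$ to $Y_2$, for each retained class. We cover its edges by growing balls, as in \cite{AP90}. Choose a piece as centre, and let $W_j$ be the union of the pieces within graph distance $j$ of it. For some $j<s$ we have $|W_{j+1}|\le J|W_j|$, where $J=K^{O(1/s)}$. Call $W_{j+1}$ a \emph{cluster}, delete the pieces of $W_j$ from the graph, and repeat. The sizes of the clusters sum to at most $Jn$, and each retained quadruple lies in $W^2\times W'^2$ for some clusters $W,W'$.

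By \eqref{eq:GKbip}, the pairs of clusters with $\min(|W|,|W'|)\le\kappa n$ account for $O(\kappa^{1/2}J^2n^3\log n)$ quadruples. This is at most $|\cQ|/4$ for a suitable $\kappa=(K_0J)^{-O(1)}$. There are at most $(J/\kappa)^2$ other pairs. So for one pair $(W,W')$, the retained quadruples in $W^2\times W'^2$ form a set $\cQ'$ of the required size.

Let $X,X'$ be the centres of $W,W'$. By \eqref{eq:dist}, $\mathrm d(uX,X')\ll s\log K$ for every rotation $u$ occurring in $\cQ'$. If $\xi=u/u'$ is the ratio of two such rotations, then $\mathrm d(X,\xi^jX)\ll js\log K$ for all $j\ge1$. Since $|X|\ge\sqrt n$, there is an integer $j\gg\log n/(s\log K)$ with $|X-\xi^jX|<|X|^2$. Then $\xi^j$ is a ratio of two non-zero elements of $X-X$. Hence $jh(\xi)\le C\log n$, as required.
\end{proof}

\section{Proof of Proposition \ref{prop:additive}}\label{sec:additive}

In this section implied constants may depend on $C$, but not on $C_1$, which is chosen last. Admissibility gives $\log\log n\ll L$. Theorem \ref{thm:GK} gives $\log n\gg C_1\Lambda$, so in particular $n$ is large.

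\subsection*{An extremal pair of subsets}
For $X,Y\subset P$ and a motion $g$, put $r_{X,Y}(g)=|X\cap g^{-1}Y|$. By Cauchy--Schwarz,
\[ \sum_gr_{P,P}(g)(r_{P,P}(g)-1)=Q(P,P)\ge\frac{(n^2-n)^2}{D(P)}\ge\tfrac14C_1\Lambda n^3. \]
By \eqref{eq:GK}, each dyadic range of values of $r_{P,P}$ contributes $O(n^3)$. Hence, for an absolute constant $c_0>0$, there is a $k$ with
\begin{equation}\label{eq:k}
e^{c_0C_1\Lambda}\le k\le ne^{-c_0C_1\Lambda}
\end{equation}
such that $\cG:=\{g:k\le r_{P,P}(g)<2k\}$ satisfies $\sum_{g\in\cG}r_{P,P}(g)^2\ge n^3/\log n$. The motions in $\cG$ are defined over $\Q(i)$, their rotations have height at most $C\log n$, and $|\cG|\ll n^3/k^2$.

Put
\[ y=e^{\sqrt{\log n}},\qquad\tau=\frac32-\frac1{\log y},\qquad\cE(X,Y)=\sum_{g\in\cG}r_{X,Y}(g)^2. \]
Among the pairs $A,B\subset P$ with $|A||B|\ge n^2/k$, fix one that maximises $\cE(A,B)/(|A||B|)^\tau$. Write $\cE=\cE(A,B)$ and $|A||B|=\varrho n^2$. Comparing with the pair $(P,P)$ and using \eqref{eq:GKbip}, we obtain
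\[ \varrho^\tau n^3/\log n\le\cE\le2Q(A,B)+|\cG|\ll\varrho^{3/2}n^3\log n. \]
Therefore
\begin{equation}\label{eq:E}
\varrho\ge e^{-O(\Lambda)}\qquad\text{and}\qquad\cE\ge n^3e^{-O(\Lambda)}.
\end{equation}

Give the functions on $\cG$ the inner product $\langle f,f'\rangle=\cE^{-1}\sum_gf(g)f'(g)$, so that $r:=r_{A,B}$ has norm $1$. An \emph{incidence} is a pair $(g,p)$ with $g\in\cG$, $p\in A$ and $gp\in B$. We give it probability $r(g)/\cE$, and we write $u$ for the rotation of $g$. For $\mathcal H\subset\cG$, $X\subset A$ and $Y\subset B$ we then have
\[ \Pr(g\in\mathcal H)=\|1_{\mathcal H}r\|^2,\qquad\Pr(g\in\mathcal H,\ p\in X,\ gp\in Y)=\langle1_{\mathcal H}r,r_{X,Y}\rangle. \]
The \emph{mass} of $X\subset A$ is $|X|/|A|$, and that of $Y\subset B$ is $|Y|/|B|$. The set-up is symmetric under exchanging $A$ with $B$ and $g$ with $g^{-1}$.

\begin{Lemma}[Bilinear bound and regularity]\label{lem:bilinear}
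Let $\alpha,\alpha'\in[y^{-2},1]$. Let $X_1,X_2,\dots\subset A$ be disjoint sets of mass at most $\alpha$, and let $Y_1,Y_2,\dots\subset B$ be disjoint sets of mass at most $\alpha'$. Then:
\begin{enumerate}
\item $\|r_{X_1,Y_1}\|^2\le(\alpha\alpha')^\tau\ll(\alpha\alpha')^{3/2}$;
\item $\|\max_jr_{X_1,Y_j}\|^2\ll\alpha^{3/2}\alpha'^{1/2}$ and $\|\max_{i,j}r_{X_i,Y_j}\|^2\ll(\alpha\alpha')^{1/2}$;
\item $\Pr(p\in X)\ge|X|/(2|A|)$ for every $X\subset A$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (1), enlarge $X_1$ and $Y_1$ to sets of sizes $\lfloor\alpha|A|\rfloor$ and $\lfloor\alpha'|B|\rfloor$. By \eqref{eq:k} and \eqref{eq:E} the product of these sizes exceeds $n^2/k$, so maximality applies. For (2), merge the $X_i$ into $O(1/\alpha)$ sets of mass at most $\alpha$, and merge the $Y_j$ similarly. Then bound the square of the maximum by a sum of squares and use (1). For (3) it suffices to treat a singleton $X$. Maximality gives $\|r-r_{X,B}\|^2\le1-1/|A|$, and so $2\langle r,r_{X,B}\rangle\ge1/|A|$.
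\end{proof}

\subsection*{The behaviour at a single prime}
\begin{Lemma}[Local dichotomy]\label{lem:local}
There is an absolute constant $c_1>0$ such that each split prime $\ell\le y$ satisfies at least one of the following.
\begin{enumerate}
\item There are functions $\psi_\ell:A\to\Q(i)^\times$ and $\phi_\ell:B\to\Q(i)^\times$ with $\Pr\big(u\sim_\ell\phi_\ell(gp)/\psi_\ell(p)\big)\ge c_1$.
\item There is an integer $m_\ell$ with $\Pr(v_\pi(u)\ne m_\ell)\ll1/\ell$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose positive absolute constants $\kappa_1,\kappa_2,\kappa_3,\eps,\eps',c_1$ in this order, each sufficiently small in terms of the earlier ones. Assume that (1) fails. Since $\bar u=u^{-1}$, it also fails with $\bar\pi$ in place of $\pi$. We may assume that $\ell>1/\eps$, since otherwise (2) is trivial.

A \emph{disc} is a set $\{z\in\Q(i):v_\pi(z-a)\ge j\}$ with $j\in\Z$. Any two discs are nested or disjoint, motions in $\cG$ map discs to discs, and each disc is partitioned into $\ell$ \emph{children}. We identify a disc with its intersection with $A$ or with $B$, as the context requires.

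\medskip\noindent\textbf{Step 1: no disc has mass in $[\eps,1-\eps]$.}
By symmetry it suffices to consider a disc $S$ with mass $\alpha\in[\eps,1-\eps]$ in $A$. By Lemma \ref{lem:bilinear}(1),
\[ 2\langle r_{S,B},r_{A\setminus S,B}\rangle\ge1-\alpha^\tau-(1-\alpha)^\tau\gg_\eps1. \]
Let $\mathcal H$ be the set of $g$ for which $gS$ has mass less than $\eps'$ in $B$. The maximal discs of mass less than $\eps'$ are disjoint, so $\|1_{\mathcal H}r_{S,B}\|^2\ll\sqrt{\eps'}$ by Lemma \ref{lem:bilinear}(2). Hence $\Pr(g\notin\mathcal H,\ p\notin S)\gg_\eps1$.

Fix $a\in S$ and put $\psi_\ell(p)=a-p$ for $p\notin S$. For $z\in S$ we have $z-p\sim_\ell\psi_\ell(p)$, and so $gz-gp\sim_\ell u\psi_\ell(p)$. Thus, if $g\notin\mathcal H$, the class of $u\psi_\ell(p)$ contains at least $\eps'|B|$ elements of $B-gp$. Given $gp$, there are at most $1/\eps'$ such classes. Choosing $\phi_\ell(gp)$ in the most likely one gives (1), a contradiction.

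\medskip\noindent\textbf{Step 2: two main discs.}
Let $S_A$ and $S_B$ be the smallest discs with mass greater than $1-\eps$ in $A$ and in $B$ respectively. Let $\omega$ be the maximum of $1/\ell$ and the masses of their children. Let $\lambda$ be the maximum of $\omega$ and the masses of $A\setminus S_A$ and $B\setminus S_B$. By Step 1, $y^{-1}\le\omega\le\lambda\le\eps$. The function $r_0:=r_{S_A,S_B}$ satisfies $\|r-r_0\|\ll\lambda^{3/4}$.

Call $g$ \emph{aligned} if $gS_A=S_B$, and let $\beta$ be the probability that $g$ is not aligned. If $g$ is not aligned and $r_0(g)\neq0$, then either $g^{-1}S_B$ lies in a child of $S_A$, or $gS_A$ lies in a child of $S_B$. Lemma \ref{lem:bilinear}(2) therefore gives $\beta\ll\omega^{1/2}+\lambda^{3/2}$.

Suppose that $\lambda$ is the mass of $A\setminus S_A$. Aligned motions map this set outside $S_B$, so parts (3) and (1) of Lemma \ref{lem:bilinear} give
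\[ \lambda\ll\Pr(p\notin S_A)\ll\lambda^{3/2}+\lambda^{3/4}\beta^{1/2}\ll\lambda^{3/2}+\lambda^{3/4}\omega^{1/4}. \]
The same bound holds if $\lambda$ is the mass of $B\setminus S_B$. Since $\lambda\le\eps$, in all cases
\begin{equation}\label{eq:outliers}
\lambda\ll\omega,\qquad\beta\ll\omega^{1/2},\qquad\|r-r_0\|\ll\omega^{3/4}.
\end{equation}

\medskip\noindent\textbf{Step 3: $\omega\ll1/\ell$.}
Let $S$ be a child of $S_A$ and let $\kappa\in\{\kappa_1,\kappa_2\}$. We claim that
\begin{equation}\label{eq:child}
\Pr\big(p\in S,\text{ and $g$ is not aligned or $gS$ has mass}<\kappa\omega\big)\ll\omega^{5/4}+\kappa^{1/4}\omega.
\end{equation}
There are four contributions, which we bound using Lemma \ref{lem:bilinear} and \eqref{eq:outliers}.
\begin{itemize}
\item Incidences with $gp\notin S_B$ contribute at most $\|r_{S,B\setminus S_B}\|\ll\omega^{3/2}$.
\item Motions with $g^{-1}S_B\subset S$ have $r_0(g)=r_{S,S_B}(g)$. Their remaining incidences contribute at most $\|r_{S,S_B}\|(\|r_{S,S_B}\|+\|r-r_0\|)\ll\omega^{3/2}$.
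\item Motions that map $S_A$ into a child of $S_B$ contribute $\ll\beta^{1/2}\omega\ll\omega^{5/4}$.
\item Aligned motions for which $gS$ has mass less than $\kappa\omega$ contribute $\ll\kappa^{1/4}\omega$.
\end{itemize}

Now suppose that $\omega\ell$ exceeds a sufficiently large absolute constant. By symmetry we may assume that some child $S$ of $S_A$ has mass $\omega$. Let $M'$ be the number of children of $S_B$ with mass at least $\kappa_1\omega$. An aligned motion maps $S$ to a single child, so \eqref{eq:child} and Lemma \ref{lem:bilinear} give $\omega\ll(M'\omega^3)^{1/2}$. Thus $M'\gg1/\omega$.

Call a child \emph{heavy} if its mass is at least $\kappa_2\omega$. To each of the $M'$ children just found, apply the symmetric forms of Lemma \ref{lem:bilinear}(3) and of \eqref{eq:child} with $\kappa=\kappa_2$. Summing, we obtain
\begin{equation}\label{eq:heavy}
\Pr(\text{$g$ is aligned, and both $p$ and $gp$ lie in heavy children})\gg\kappa_1.
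\end{equation}

Identify the children of each of $S_A$ and $S_B$ with $\F_\ell$, by translating, dividing by a power of $\pi$, and reducing modulo $\pi$. An aligned motion $g$ induces an affine bijection $\tilde g$ of $\F_\ell$, which we regard as a line in $\F_\ell^2$. Its slope is the reduction of $u\pi^{-m}$, where $m$ is the common value of $v_\pi(u)$ for aligned motions. The heavy children of both discs lie in a set $X\subset\F_\ell$ of size $M:=\lceil2/(\kappa_2\omega)\rceil$. Note that $M\ge1/\eps$ and that $\ell/M$ is large.

Each pair $(S,S')$ of heavy children has $\|r_{S,S'}\|^2\ll\omega^3$. So Cauchy--Schwarz bounds the following two contributions to \eqref{eq:heavy}.
\begin{itemize}
\item Motions for which $\tilde g$ contains fewer than $\kappa_3M$ heavy pairs contribute
\[ \ll(\kappa_3M\cdot M^2\omega^3)^{1/2}\ll_{\kappa_2}\kappa_3^{1/2}. \]
\item For any set $\mathcal Y$ of heavy pairs, the incidences for which $(p,gp)$ lies over $\mathcal Y$ contribute
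\[ \ll(M|\mathcal Y|\omega^3)^{1/2}\ll_{\kappa_2}(|\mathcal Y|/M^2)^{1/2}. \]
\end{itemize}
By repeated use of Lemma \ref{lem:pencil}, the lines $\tilde g$ containing at least $\kappa_3M$ heavy pairs split into $O_{\kappa_3}(1)$ pencils and fewer than $\kappa_3M$ other lines. Let $\mathcal Y$ consist of the heavy pairs that lie on one of these other lines or are the centre of one of the pencils. Then $|\mathcal Y|\le2\kappa_3M^2$, so the two contributions above are negligible in \eqref{eq:heavy}.

Hence there is one pencil such that, with probability $\gg_{\kappa_3}1$, the line $\tilde g$ belongs to it and $(p,gp)$ does not lie over its centre. If the pencil is parallel, this fixes the class of $u$ under $\sim_\ell$. If it has centre $(x_0,x_0')$, then the slope of $\tilde g$ is $(x'-x_0')/(x-x_0)$, where $x$ and $x'$ are the children containing $p$ and $gp$. In either case (1) holds, a contradiction.

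\medskip\noindent\textbf{Step 4: conclusion.}
Steps 1--3 also apply to $\bar\pi$, giving discs $S_A'$ and $S_B'$. By \eqref{eq:outliers}, some motion is aligned at both primes. So the motions aligned at $\bar\pi$ have $v_{\bar\pi}(u)=-m$. The function $r_1:=r_{S_A\cap S_A',\,S_B\cap S_B'}$ satisfies $\|r-r_1\|^2\ll\ell^{-3/2}$.

If $v_\pi(u)>m$, then $gS_A$ meets at most one child of $S_B$. Also $v_{\bar\pi}(u)<-m$, so $g^{-1}S_B'$ meets at most one child of $S_A'$. Lemma \ref{lem:bilinear}(2) now gives $\|1_{v_\pi(u)>m}r_1\|^2\ll1/\ell$. The case $v_\pi(u)<m$ is the same with $\pi$ and $\bar\pi$ exchanged. This proves (2).
\end{proof}

\subsection*{Combining the primes}
Let $\cS$ be the set of split primes $\ell\le y$ that satisfy Lemma \ref{lem:local}(1), and let $\Sigma$ be its weight. Call an incidence $(g,p)$ \emph{good} if
\begin{itemize}
\item the $\ell\in\cS$ with $u\sim_\ell\phi_\ell(gp)/\psi_\ell(p)$ have weight at least $c_1\Sigma/2$, and
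\item at most $\sqrt{\log n}$ split primes $\ell\le y$ outside $\cS$ have $v_\pi(u)\ne m_\ell$.
\end{itemize}
The first condition has probability at least $c_1/2$. The count in the second has mean $O(\log\log n)$. So an incidence is good with probability at least $c_1/4$.

A \emph{good triple} $(g,p,q)$ consists of a good incidence $(g,p)$ and a point $q\ne p$ of $A\cap g^{-1}B$. By \eqref{eq:k} and \eqref{eq:E}, the number of good triples is at least
\begin{equation}\label{eq:triples}
c_1\cE/4-2k|\cG|\ge n^3e^{-O(\Lambda)}.
\end{equation}
It follows that
\begin{equation}\label{eq:Sigma}
\Sigma\ll\log n.
\end{equation}
Indeed, otherwise Lemma \ref{lem:count}(2) with $H=2C\log n$ shows that each pair $(p,gp)$ arises from $O(1)$ good incidences. There would then be only $O(n^2k)$ good triples, contrary to \eqref{eq:k} and \eqref{eq:triples}.

Define the \emph{signature} of $g$ to be the vector of the $v_\pi(u)$ over split $\ell\notin\cS$. Fix $p$ and $q$, and put $t=N(q-p)$. For a good triple $(g,p,q)$ we have $|v_\pi(u)|\le v_\ell(t)$, and $t$ has $O(e^L)$ prime factors counted with multiplicity. Since $h(u)\le C\log n$, only $O(\sqrt{\log n})$ primes $\ell>y$ have $v_\pi(u)\ne0$. Together with the second condition for goodness, this shows that the signature is specified by $O(\sqrt{\log n})$ prime factors of $t$ and its values there. So, given $p$ and $q$, there are $e^{O(\Lambda)}$ possible signatures.

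For each $t$, take a largest family of good triples with the same $p$, the same $q$, the same signature, and $N(q-p)=t$. Let $d_t$ be its size, and let $\nu(t)$ be the number of pairs in $P^2$ at squared distance $t$. By \eqref{eq:triples}, $\sum_t\nu(t)d_t\ge n^3e^{-O(\Lambda)}$. Since $\sum_t\nu(t)^2\ll n^3\log n$, Cauchy--Schwarz gives $\sum_td_t^2\ge n^3e^{-O(\Lambda)}$.

Each ordered pair $g_1,g_2$ from one of these families gives a different quadruple $(g_1p,g_1q,g_2p,g_2q)$. Put $c_2=c_1^2/8$. By Cauchy--Schwarz, for a proportion at least $c_2$ of the pairs, the two sets of primes in the first condition for goodness share weight at least $c_2\Sigma$. We have therefore found $n^3e^{-O(\Lambda)}$ quadruples $(p_1,q_1,p_2,q_2)$ whose rotation $u$ satisfies
\begin{gather}
v_\pi(u)=0\quad\text{for all split }\ell\notin\cS,\label{eq:Sunit}\\
u\sim_\ell\phi_\ell(p_2)/\phi_\ell(p_1)\quad\text{for a set of $\ell\in\cS$ of weight at least }c_2\Sigma.\label{eq:pred}
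\end{gather}

By dyadic pigeonholing, we may pass to a subset $\cQ$ of these, with set of rotations $\cU$, in which each rotation occurs between $R$ and $2R$ times. We have $|\cQ|\ge n^3/K_0$ for some $K_0=e^{O(\Lambda)}$ with $K_0\ge\max(100,\log n)$. Put $K=K_0|\cU|$, so that
\begin{equation}\label{eq:R}
n^3/(2K)\le R\ll n^3K_0^2/K.
\end{equation}
The quadruples with a fixed rotation solve \eqref{eq:rot}, so $E(P)\ge R$. It now suffices to prove that
\begin{equation}\label{eq:goal}
R\gg n^3K_0^{-O(1)}K^{-1/2}.
\end{equation}
Indeed, \eqref{eq:R} then gives $K\le K_0^{O(1)}$, and hence $E(P)\ge n^3e^{-O(\Lambda)}$.

Apply Lemma \ref{lem:cluster} with $s$ a large absolute constant. We obtain $\cQ'\subset\cQ$ with $|\cQ'|\ge n^3/K'$, where $K'\ge1$ and $K'^{22}\le K_0^{O(1)}K^{1/4}$. Any two of its rotations satisfy $h(u/u')\le H$, where $\log K\le H\ll\log K$. Let $T$ be a large constant depending only on $C$.

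\medskip\noindent\textbf{The case $\Sigma\le TH$.}
By \eqref{eq:Sunit} and Lemma \ref{lem:count}(1) with $\eta$ small, $\cQ'$ involves $O(K^{1/4})$ rotations. One of them occurs $\gg n^3/(K'K^{1/4})$ times, which gives \eqref{eq:goal}.

\medskip\noindent\textbf{The case $\Sigma>TH$.}
Here \eqref{eq:Sigma} gives $K\le n^{1/10}$. Since $\log n\gg C_1\Lambda$, we also have $K'^{22}\le n^{1/10}$. By \eqref{eq:pred} and Lemma \ref{lem:count}(2), each pair $(p_1,p_2)$ occurs in $\cQ'$ with $O(1)$ different motions. So at least half of $\cQ'$ comes from motions $g$ with $r_{P,P}(g)\gg n/K'$. By \eqref{eq:GK} there are $O(nK'^2)$ such motions, and each carries at most $n^2$ quadruples. Hence $\gg n/K'$ of them carry $\gg n^2/K'^3$ members of $\cQ'$ each.

By Lemma \ref{lem:pencil} over $\Q(i)$, the graphs of $\gg n/K'^{19}$ of these motions form a pencil. This number exceeds $|\cU|$. Concurrent lines have distinct slopes, so the pencil is parallel. Its common rotation occurs $\gg n^3/K'^{22}$ times in $\cQ$. This gives \eqref{eq:goal} and completes the proof. \qed

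\section{Proof of Proposition \ref{prop:structure}}\label{sec:structure}

Let $P$ be a counterexample of size $n$. Implied constants may depend on $C$, but not on $C_0$. Put
\[ \Lambda=L\sqrt{\log n},\qquad\Delta=\frac{\log n}{C_0L^3}. \]
By \eqref{eq:nlarge}, $\Delta\ge L$.

Every subset of $P$ with at least $\gamma n$ points is $(2C,L)$-admissible and satisfies the hypothesis of Proposition \ref{prop:additive}. Using that proposition and the Balog--Szemer\'edi--Gowers theorem repeatedly, we find disjoint sets $P_1,P_2,\dots\subset P$ with
\[ |P_i|\ge n/K,\qquad|P_i+P_i|\le K|P_i|,\qquad K=e^{O(\Lambda)}, \]
whose union $P^\circ$ has size $n_0\ge(1-\gamma)n$. We may assume that $e^L\le K\le n^{1/10}$.

Let $Z$ be the difference of two independent uniformly random points of $P^\circ$. A \emph{level} is a pair $\lambda=(\pi,j)$, where $\pi$ is any Gaussian prime and $j\ge1$. Put $w_\lambda=\log N(\pi)$ and $\rho_\lambda=\Pr(\pi^j\mid Z)$. Then
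\begin{equation}\label{eq:product}
\sum_\lambda w_\lambda\Big(\rho_\lambda-\frac1{n_0}\Big)=\E\big[1_{Z\ne0}\log N(Z)\big]\le e^L.
\end{equation}
Call $\lambda$ \emph{coarse} if $\rho_\lambda\ge K^3/n_0$, and \emph{fine} otherwise.

\begin{Lemma}[Fine levels are negligible]\label{lem:fine}
We have $\sum_{\lambda\ \mathrm{fine}}w_\lambda(\rho_\lambda-1/n_0)\ll\Delta$.
\end{Lemma}

\begin{proof}
Call $\ell$ \emph{exceptional} if $\rho_{(\pi,1)}\ge1/2$ for some $\pi\mid\ell$. By \eqref{eq:product} there are $O(e^L)$ exceptional primes. For each $\pi$, the levels with $\rho_\lambda>1/n_0$ have total weight at most $e^L$. So the fine levels above exceptional primes contribute $\ll e^{2L}K^3/n\ll1$.

Let $z\in P-P$ be non-zero and put $t=N(z)$. When $Z\neq0$ we have $\sum_{\pi\nmid Z}v_\pi(z)\log N(\pi)\le h(z/Z)\le C\log n$. Taking expectations gives
\begin{equation}\label{eq:nonexc}
\sum_{\ell\text{ not exceptional}}v_\ell(t)\log\ell\le2C\log n.
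\end{equation}

Let $\lambda=(\pi,j)$ be fine, with $\rho_\lambda>1/n_0$. Some class modulo $\pi^j$ contains $\lceil n_0\rho_\lambda\rceil$ points of $P$, and $2\le\lceil n_0\rho_\lambda\rceil\le K^3+1$. By Theorem \ref{thm:GK}, these points determine $\gg n\rho_\lambda/\Lambda$ squared distances, all divisible by $N(\pi)^j$. Sum with weights $w_\lambda$ over all such levels above non-exceptional primes. By \eqref{eq:nonexc}, each squared distance is counted with total weight at most $4C\log n$. So these levels satisfy
\[ \sum w_\lambda\rho_\lambda\ll\frac{\Lambda D(P)\log n}n\le\frac{\Lambda\log n}{\mu(n)}\le\Delta.\qedhere \]
\end{proof}

Choose an index $i$ with probability $|P_i|/n_0$. Let $x$ be the sum of two independent uniformly random points of $P_i$, and put $F=P_i\cap(x-P_i)$. Given $i$ and $x$, the first of the two points is uniform on $F$. So the uniform measure on $F$ averages to that on $P_i$, which in turn averages to that on $P^\circ$. Moreover
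\[ \E\frac1{|F|}=\E\frac{|P_i+P_i|}{|P_i|^2}\le\frac{K^2}n. \]
For $\lambda=(\pi,j)$, let $V_\lambda$ be the sum of the variances of $|F\cap S|/|F|$ over the classes $S$ modulo $\pi^j$.

\begin{Lemma}[Variance bound]\label{lem:var}
We have $\sum_{\lambda\ \mathrm{coarse}}w_\lambda V_\lambda\ll\Delta$.
\end{Lemma}

\begin{proof}
Let $Z^*$ be the difference of two uniformly random points of $F$, independent given $F$. Then
\[ \Pr(Z^*\ne0,\ \pi^j\mid Z^*)\ge\rho_\lambda+V_\lambda-K^2/n. \]
For $s>0$ the function $e^{-s|z|^2}$ is positive definite, so $\E e^{-s|Z^*|^2}\ge\E e^{-s|Z|^2}$ by convexity. Since $\log(1+t)=\int_0^\infty(1-e^{-st})e^{-s}\,ds/s$, it follows that $\E\log(1+N(Z^*))\le\E\log(1+N(Z))$. Therefore
\[ \sum_{\lambda\text{ coarse}}w_\lambda\Big(\rho_\lambda+V_\lambda-\frac{K^2}n\Big)\le\sum_\lambda w_\lambda\Big(\rho_\lambda-\frac1{n_0}\Big)+\log2. \]
For coarse $\lambda$ we have $K^2/n\le\rho_\lambda/K$. By \eqref{eq:product}, the terms $K^2/n$ therefore contribute $O(e^L/K)=O(1)$. Now apply Lemma \ref{lem:fine}.
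\end{proof}

When $V_\lambda$ is small, $P^\circ$ is close to uniform on a coset. The proof uses the familiar analysis of almost idempotent measures, as in Fournier \cite{F77}.

\begin{Lemma}[Approximate cosets]\label{lem:coset}
Let $\lambda=(\pi,j)$ and $G=\Z[i]/(\pi^j)$.
\begin{enumerate}
\item If one class modulo $\pi^j$ contains at least $\frac34n_0$ points of $P^\circ$, then $1-\rho_\lambda\ll V_\lambda$.
\item Either $\rho_\lambda\ll V_\lambda$, or there is a subgroup $H\le G$ with $\Pr(Z\in H)\ge0.96$ and $\rho_\lambda\le1/|H|+O(V_\lambda)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\chi$ be a character of $G$, and let $f$, $f_i$ and $f_F$ be its averages over $P^\circ$, $P_i$ and $F$. Put $b(\chi)=|f|^2=\E\chi(Z)$ and $v(\chi)=\E|f_F-f|^2$. By Parseval, $b$ and $v$ have averages $\rho_\lambda$ and $V_\lambda$ over all $\chi$.

Since $F=x-F$, we have $f_F=\chi(x)\overline{f_F}$, and so $|f-\chi(x)\bar f|\le2|f-f_F|$. Squaring and averaging gives $b(1-|\E\chi(x)|)\le2v$. Also $|\E\chi(x)|\le\E|f_i|^2\le b+v$. Hence
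\begin{equation}\label{eq:idem}
b(\chi)(1-b(\chi))\le3v(\chi).
\end{equation}
Under the hypothesis of (1) we have $b\ge1/4$ everywhere, and averaging \eqref{eq:idem} proves (1).

For (2), let $\Gamma=\{\chi:b(\chi)\ge0.99\}$. This set is symmetric and contains the trivial character. By \eqref{eq:idem}, $\rho_\lambda\le|\Gamma|/|G|+O(V_\lambda)$. The inequality $1-b(\chi\chi')\le2(1-b(\chi))+2(1-b(\chi'))$ shows that $b\ge0.96$ on $\Gamma\cdot\Gamma$. So \eqref{eq:idem} gives $|\Gamma\cdot\Gamma|-|\Gamma|\ll V_\lambda|G|$. If $|\Gamma\cdot\Gamma|\ge\frac32|\Gamma|$, then $\rho_\lambda\ll V_\lambda$. Otherwise $\Gamma\cdot\Gamma$ is a subgroup, by Kneser's theorem \cite[Chapter 5]{TV}, and we take $H$ to be its annihilator.
\end{proof}

Let $j_\pi$ be the number of $j\ge1$ for which some class modulo $\pi^j$ contains at least $\frac34n_0$ points of $P^\circ$. Call these the \emph{majority classes}, and put $d=\prod_\pi\pi^{j_\pi}$. For $z\ne0$ write $z/d=a_z/b_z$ in lowest terms.

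\medskip\noindent\textbf{The denominators.}
Let $\varphi(p)$ be the sum of $w_\lambda$ over the levels that have a majority class not containing $p$. For distinct $p,q\in P^\circ$,
\begin{equation}\label{eq:den}
\log N(b_{p-q})\le\varphi(p)+\varphi(q).
\end{equation}
Levels with a majority class are coarse, and that class contains a proportion at least $\rho_\lambda$ of $P^\circ$. By Lemmas \ref{lem:var} and \ref{lem:coset}(1), the mean of $\varphi$ on $P^\circ$ is therefore $O(\Delta)$.

\medskip\noindent\textbf{The numerators.}
We claim that
\begin{equation}\label{eq:num}
\E\big[1_{Z\ne0}\log N(a_Z)\big]=\sum_\pi\sum_{j>j_\pi}w_\lambda\Big(\rho_\lambda-\frac1{n_0}\Big)\le\log n+O(\Delta).
\end{equation}
By the last three lemmas, it suffices to bound $\sum w_\lambda/|H|$ over the coarse levels with $j>j_\pi$ at which Lemma \ref{lem:coset}(2) provides a subgroup $H$. We may also assume $|H|\le n$, since otherwise $1/|H|\le\rho_\lambda/2$ and so $\rho_\lambda\ll V_\lambda$.

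Some coset of $H$ contains at least $0.96n_0$ points of $P^\circ$. Hence $H$ has an element not divisible by $\pi^{j_\pi+1}$. If $\pi\mid\ell$, this gives $|H|\ge\ell^{j-j_\pi}$ for odd $\ell$, and $|H|\ge2^{(j-j_\pi)/2}$ for $\ell=2$. By Mertens' theorem in progressions, the split primes contribute at most
\[ 2\sum_{\substack{\ell\le n\\\ell\text{ split}}}\frac{\log\ell}{\ell-1}=\log n+O(1). \]
The other levels contribute $O(1)$, except for those with $\ell\equiv3\pmod4$, $j=j_\pi+1$ and $|H|=\ell$.

For these, $H$ is cyclic. So if $Z'$ is an independent copy of $Z$, then $\ell$ divides $\operatorname{Im}(\bar ZZ')$ with probability at least $0.9$. A line contains at most $D(P)+1$ points of $P$, so this integer vanishes with probability at most $(D(P)+2)/n_0<0.1$. Its absolute value is at most $\exp(e^L)$. These primes therefore satisfy $\sum\log\ell\ll e^L$, and hence $\sum(\log\ell)/\ell\ll L\le\Delta$. This proves \eqref{eq:num}.

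\medskip\noindent\textbf{Choosing $P'$.}
Put $\xi(z)=\log N(a_z)-\log n$ for $z\neq0$, and $\xi(0)=0$. By \eqref{eq:num}, $\E\xi(Z)\le O(\Delta)$. For $s\ge0$, there are $O(ne^{-s/2})$ non-zero $z$ with $\xi(z)\le-s$ and $\log N(b_z)\le s/2$. Each is taken by $Z$ with probability at most $1/n_0$. Integrating over $s$ and using \eqref{eq:den}, we get $\E\max(-\xi(Z),0)\ll\Delta$. Consequently $\E\max(\xi(Z),0)\ll\Delta$.

Fix $p_0\in P^\circ$ such that $\max(\xi(p-p_0),0)$ has mean $O(\Delta)$ over $p\in P^\circ$, and let
\[ P'=\Big\{p\in P^\circ:\ \varphi(p)\le\tfrac\delta4\log n,\quad\xi(p-p_0)\le\tfrac\delta4\log n\Big\}. \]
By Markov's inequality, $|P^\circ\setminus P'|\ll n\Delta/(\delta\log n)\ll\gamma n/C_0$. So $|P'|\ge(1-2\gamma)n$.

Let $z=p-q$ with $p,q\in P'$ distinct. Then $N(b_z)\le n^{\delta/2}$ by \eqref{eq:den}, and $N(z/d)\le4n^{1+\delta/4}$ by the triangle inequality through $p_0$. Thus $N(a_z)\le4n^{1+3\delta/4}\le n^{1+\delta}$. \qed

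\section{Proof of Proposition \ref{prop:resolve}}\label{sec:resolve}

Let $P$ be a counterexample of least size $n$, and suppose that $P'$ and $d$ are as in Proposition \ref{prop:structure}. By \eqref{eq:nlarge}, $\gamma n^\delta$ is large.

Let $\ell$ be a split prime with $n^\delta<\ell\le n^{1-\delta}$. Then $\ell\nmid N(b)$ for each of the denominators $b$, so all elements of $(P'-P')/d$ are integral at $\pi$. By the pigeonhole principle there is a set $P_\ell\subset P'$ with
\[ |P_\ell|=\lceil(1-2\gamma)n/\ell\rceil\le n/\ell \]
such that $\pi\mid a$ for each of its non-zero differences $da/b$. For two such differences $z,z'$, cancelling $\pi$ gives
\[ h(z/z')\le\log(n^{1+2\delta}/\ell)\le3\log(n/\ell)\le4\log|P_\ell|. \]
So $P_\ell$ is $(C,L)$-admissible. Put $\theta=1/2+1/L$. By the minimality of $n$,
\begin{equation}\label{eq:minimal}
D(P_\ell)\ge\frac{(1-2\gamma)n}{\ell\,\mu(n/\ell)}=\frac{(1-2\gamma)n}{\mu(n)}\cdot\frac1\ell\Big(1-\frac{\log\ell}{\log n}\Big)^{-\theta}.
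\end{equation}

If $t$ is a squared distance of $P'$, then the numerator of $t/N(d)$ in lowest terms is at most $n^{1+\delta}$. This numerator is divisible by $\ell$ whenever $t$ is a squared distance of $P_\ell$. Taking logarithms and summing over $t$, we obtain
\begin{equation}\label{eq:wirsing}
(1+\delta)D(P)\log n\ge\sum_\ell D(P_\ell)\log\ell.
\end{equation}

By Mertens' theorem in progressions and partial summation,
\[ \sum_\ell\frac{\log\ell}\ell\Big(1-\frac{\log\ell}{\log n}\Big)^{-\theta}=\frac{\log n}2\int_\delta^{1-\delta}\sigma^{-\theta}\,d\sigma+O(\delta^{-1}). \]
The error term is at most $\gamma\log n$ in absolute value, by \eqref{eq:nlarge}. We have $2(1-\theta)=1-20\gamma$, and $\delta^{1-\theta}=\gamma(10L)^{2/L}\le2\gamma$ since $L\ge20$. Hence
\[ \frac12\int_\delta^{1-\delta}\sigma^{-\theta}\,d\sigma=\frac{(1-\delta)^{1-\theta}-\delta^{1-\theta}}{1-20\gamma}\ge\frac{1-3\gamma}{1-20\gamma}\ge1+17\gamma. \]
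Combining this with \eqref{eq:minimal} and \eqref{eq:wirsing} gives
\[ D(P)\ge\frac{(1-2\gamma)(1+16\gamma)}{1+\delta}\cdot\frac n{\mu(n)}>\frac n{\mu(n)}. \]
So $P$ is not a counterexample. This contradiction proves Proposition \ref{prop:resolve}, and with it Theorem \ref{thm:tech}. \qed

\end{document}
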